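\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbP}{\mathbb P}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcG}{\mathcal G}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcW}{\mathcal W}
\newcommand{\un}{\mathbf 1}
\def\d{\partial}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\newcommand{\Id}{\mathrm{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
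\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Fibonacci conformal blocks and Rogers--Ramanujan series]{Hodge theory of Fibonacci conformal blocks and the Rogers--Ramanujan series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The higher Toledo invariants of quantum representations of mapping class groups form a cohomological field theory, constructed by Deroin and March\'e. Godfard refined it to a theory that records the Chern characters of the Hodge bundles of conformal blocks. Deroin and March\'e found the $R$-matrix of their theory to first order. We determine the $R$-matrix of both theories to all orders for the Fibonacci representations: it is given by the expansion at $q=1$ of the two Rogers--Ramanujan series, with an extra variable that keeps track of the Hodge degree. This yields all Chern characters of the Hodge bundles, and all higher Toledo invariants, in every genus. The main step is an algebraic description of the Hodge filtration. For sufficiently many marked points, it is the filtration of the conformal blocks of the $(2,5)$ minimal model by the number of insertions of the stress tensor.
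\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

A modular functor assigns a projectively flat vector bundle of conformal blocks to each moduli space of curves with colored marked points. Because of factorization, the Chern characters of these bundles form a cohomological field theory (CohFT). By the work of Givental and Teleman \cite{Giv01,Tel12}, a semisimple CohFT is determined by its Frobenius algebra and by one matrix-valued power series, the $R$-matrix. For the bundles of conformal blocks, projective flatness makes the $R$-matrix easy to identify, and this gives closed formulas for the Chern characters \cite{MOPPZ17,DGT22}.\\

When the modular functor is not unitary, there are much finer invariants. The invariant Hermitian form is then indefinite, and the bundle splits into a positive and a negative part. Deroin and March\'e \cite{DM22} proved that the differences of the Chern characters of the two parts form a CohFT. Its degree $0$ term is the signature and its degree $1$ term is the Toledo invariant. Godfard \cite{God24} proved that conformal blocks carry complex variations of Hodge structure compatible with factorization. The Chern characters of the Hodge bundles, weighted by powers of a variable~$y$, form a CohFT that specializes to the previous one at $y=-1$.\\

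These works lead to the problem of finding the $R$-matrix. For the $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$ theories, the Frobenius algebras are described in \cite{DM22,God24}, and the linear term of the $R$-matrix at $y=-1$ is computed in \cite{DM22}. As far as we know, the full series has not been found for any theory in which it is nontrivial. The usual methods do not apply: the Hodge bundles are not projectively flat, no Euler vector field is available to fix the $R$-matrix, and the Hodge structure of \cite{God24} is produced by non-abelian Hodge theory, so that it is not explicit.\\

We solve this problem for the Fibonacci modular functor, that is, the $\mathrm{SO}(3)$ theory at a fifth root of unity, which is the principal example of \cite{DM22}. Its Frobenius algebra is the quadratic field $\mbQ(y)[\tau]/(\tau^2-\tau-y)$. We show that, up to a common normalizing factor, the two columns $R^{-1}(z)\un$ and $R^{-1}(z)\tau$ of the inverse $R$-matrix are the expansions at $q=e^z\to 1$ of
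$$
q^{11/60}\sum_{d\ge 0}\frac{y^d q^{d^2+d}}{(1-q)\cdots(1-q^d)}\qquad\text{and}\qquad q^{-1/60}\sum_{d\ge 0}\frac{y^d q^{d^2}}{(1-q)\cdots(1-q^d)}.
$$
The precise statement is Theorem~\ref{theorem:R-matrix}. It connects three known appearances of the non-unitary Fibonacci theory.
\begin{itemize}
\item {\it Complex hyperbolic geometry}. For $(g,n)=(0,4),(0,5),(1,2),(1,3),(2,1)$, the Fibonacci representation is the holonomy of a complex hyperbolic structure on a compactification of $\cM_{g,n}$ \cite{DM22}.
\item {\it Partition identities}. The theory is realized by the $(2,5)$ Virasoro minimal model, whose characters are the two series above at $y=1$. Feigin and Frenkel \cite{FF93} interpreted the summation index $d$ as the Poincar\'e--Birkhoff--Witt degree, and studied the resulting filtration on coinvariants in genus $0$.
\item {\it Gauge theory}. In physics, the theory is obtained by twisting a three-dimensional supersymmetric abelian gauge theory \cite{GKLSY21}, whose Bethe equation is a one-parameter deformation of the Fibonacci fusion rule.
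\end{itemize}

\medskip

Here is the plan of the paper.\\

In Section~\ref{section:blocks}, we collect the facts about conformal blocks and their Hodge structures that we use. We compute the ranks of the Hodge bundles and their degrees along the curve traced out by one moving marked point.\\

In Section~\ref{section:series}, we consider symmetric sections of a line bundle on a power of a curve that vanish on the diagonals. We express the Chern characters of the bundles of such sections through the Rogers--Ramanujan series.\\

In Section~\ref{section:filtration}, we filter the conformal blocks by the number of stress tensors needed to detect them. The graded pieces are the spaces of Section~\ref{section:series}. A stability argument shows that the Hodge filtration is the only one of maximal degree among the filtrations satisfying Griffiths transversality. Comparing degrees, we find that the two filtrations coincide on $\cM_{g,n}$ for $n\ge 2g+6$ (Theorem~\ref{theorem:filtration}).\\

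In Section~\ref{section:R-matrix}, we deduce the $R$-matrix. For large $n$, one of the two idempotents of the Frobenius algebra contributes only to high powers of $y$. This isolates one row of the matrix, and Galois conjugation gives the other. The resulting formula holds on $\oM_{g,n}$ for all $g$ and $n$.\\

Several ingredients are borrowed. The description of the graded pieces by symmetric functions vanishing on diagonals goes back to \cite{FF93,SF94}. The relation between transversal filtrations and stability of Higgs bundles is due to Simpson \cite{Sim92,Sim10}. The computation in Section~\ref{section:series} is a universality argument of the kind used in \cite{EGL01}, and expansions of such $q$-series at $q=1$ are studied in \cite{GZ21}. Reading an $R$-matrix from the stable cohomology of the moduli spaces of smooth curves is the method of \cite{Tel12,MOPPZ17}. For Knizhnik--Zamolodchikov local systems in genus $0$, the relation between Hodge filtrations and representation theory is investigated in \cite{BFM23}. What is new here is the identification of the Hodge filtration in all genera and the formula for the $R$-matrix. We prove nothing about the $\mathrm{SO}(3)$ theories at other roots of unity.\\

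\section{Fibonacci conformal blocks and their Hodge structure}\label{section:blocks}

This section recalls the Virasoro model of the Fibonacci representations and the CohFT attached to it. It also contains the two numerical consequences of factorization that we need.

\subsection{Conformal blocks and correlators}\label{subsection:blocks}

The simple Virasoro vertex algebra of central charge $c=-22/5$ has two simple modules. We label them by the {\it colors} $\un$ and $\tau$. Their conformal weights are $0$ and $h=-1/5$, the fusion rule is $\tau\times\tau=\un+\tau$, and the vacuum vector satisfies
\begin{equation}\label{eq:null vector}
L_{-2}^2|0\rangle=\tfrac35L_{-4}|0\rangle.
\end{equation}

For a smooth curve $C$ with marked points $p_1,\ldots,p_n$ of colors $\lambda_1,\ldots,\lambda_n$, the space of {\it conformal blocks} is the dual of the space of coinvariants of the tensor product of the corresponding modules. We let changes of local coordinates act on each module so that the highest weight vector is fixed. Conformal blocks form projectively flat bundles $V_{g,n}(\lambda_1,\ldots,\lambda_n)$ on $\cM_{g,n}$. They satisfy propagation of the vacuum, factorization and sewing, and they form a modular functor \cite{BFM91,DGT21,DGT24,Gui24,DW25}. We write $V_{g,n}$ when all colors equal $\tau$.\\

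A modular category with this fusion rule is determined by the twist of $\tau$ \cite{Ost03}. The twist $e^{2\pi ih}$ gives one of the two non-unitary Fibonacci theories, and the other one is its dual. The two remaining Galois conjugates are unitary, and their Hodge structures are trivial.\\

Choose a projective structure on $C$. For a block $\varphi$ and $d\ge0$, let $T_d(\varphi)$ be the value of $\varphi$ on the highest weight vectors at the points $p_i$ and on the vector $L_{-2}|0\rangle$ at $d$ further points $z_1,\ldots,z_d$. This {\it correlator} is a symmetric meromorphic section of $(\omega_C^2)^{\boxtimes d}$ on $C^d$. A block is determined by its correlators, since each module is generated by its highest weight vector. The only poles of $T_d$ lie on the diagonals and at the marked points of color $\tau$. In projective coordinates,
\begin{align}
T_d(z_1,z_2,\ldots)&=\frac{h}{(z_1-p_i)^2}T_{d-1}(z_2,\ldots)+O\Big(\frac1{z_1-p_i}\Big),\label{eq:Ward at a point}\\
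T_d(z_1,z_2,\ldots)&=\frac{c/2}{z_{12}^4}T_{d-2}(z_3,\ldots)+\Big(\frac2{z_{12}^2}+\frac{\d_{z_2}}{z_{12}}+\frac3{10}\d_{z_2}^2\Big)T_{d-1}(z_2,\ldots)+O(z_{12}),\label{eq:Ward on the diagonal}
\end{align}
where $z_{12}=z_1-z_2$. These are the Ward identities. The constant term in~\eqref{eq:Ward on the diagonal} comes from~\eqref{eq:null vector}.

\begin{definition}
For a line bundle $M$ on $C$, denote by $W_d(M)$ the space of symmetric sections of $M^{\boxtimes d}$ on $C^d$ that vanish on all diagonals $z_i=z_j$. In particular, $W_0(M)=\mbC$ and $W_1(M)=H^0(C,M)$. On a space of conformal blocks, define a decreasing filtration by
$$
K^d:=\{\varphi\,|\,T_j(\varphi)=0\text{ for all }j<d\}.
$$
\end{definition}

Suppose that all colors equal $\tau$, and put $D=p_1+\cdots+p_n$. By \eqref{eq:Ward at a point} and \eqref{eq:Ward on the diagonal}, the first nonzero correlator of a block has at most simple poles along $D$ and vanishes on the diagonals. Hence $T_d$ gives an injection
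\begin{equation}\label{eq:injection}
K^d/K^{d+1}\hookrightarrow W_d\big(\omega_C^2(D)\big).
\end{equation}
A change of projective structure modifies $T_d$ by terms involving only $T_j$ with $j<d$. So neither the filtration nor the map~\eqref{eq:injection} depends on this choice.

\subsection{Moving one marked point}\label{subsection:moving point}

Fix a smooth stable curve $(C,p_1,\ldots,p_n)$ of genus $g$ with $n\ge1$, and add a further point $x$. All these points have color $\tau$. The blocks form a bundle $\mcE$ on $C\setminus D$.\\

In a coordinate chart for $x$, the connection is given by the operator $L_{-1}$, so that
\begin{equation}\label{eq:connection}
T_d(\nabla_x\varphi)=\d_xT_d(\varphi)-\operatorname{Res}_{z=x}T_{d+1}(\varphi)(z,\cdot)\,dz.
\end{equation}
Flat sections transform as $h$-differentials under a change of chart. In other words, $\nabla$ is a flat connection on $\mcE\otimes\omega_C^{-1/5}$.\\

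Let $w=x-p_i$. The sewing theorem says that every flat section near $p_i$ is uniquely a sum $\varphi'+\varphi''$ of flat sections with
\begin{equation}\label{eq:collision}
T_d(\varphi')=w^{1/5}\big(T_d(\varphi_\tau)+O(w)\big),\qquad T_d(\varphi'')=w^{2/5}\big(T_d(\varphi_\un)+O(w)\big)
\end{equation}
for $z_1,\ldots,z_d$ away from $p_i$, the expressions in brackets being holomorphic in $w$. Here $\varphi_\lambda$ lies in the space $V_\lambda^{(i)}$ of blocks on $(C,p_1,\ldots,p_n)$ with color $\lambda$ at $p_i$ and color $\tau$ elsewhere. This identifies the space of flat sections with $V^{(i)}_\tau\oplus V^{(i)}_\un$. We call the two summands the {\it channels}.\\

We extend $\mcE$ to $C$ by taking the sections $w^{-1/5}\varphi'$ and $w^{-2/5}\varphi''$ as generators near $p_i$. Then $\mcE_{p_i}=V^{(i)}_\tau\oplus V^{(i)}_\un$, and the correlators extend holomorphically, with value $T_d(\varphi_\tau)+T_d(\varphi_\un)$ at $x=p_i$.\\

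Choose a finite cover $\nu\colon B\to C$ by a smooth connected curve, with all ramification indices over $D$ divisible by~$5$, and a fifth root of $\nu^*\omega_C$. The flat sections generate a subsheaf $\mcF\subset\nu^*\mcE\otimes(\nu^*\omega_C)^{-1/5}$, which is a flat bundle on the whole of $B$. Degrees on $B$ will always be divided by $\deg\nu$. A subbundle $S\subset\mcE$ induces a subbundle of $\mcF$, whose degree we denote by $\delta(S)$. The exponents in~\eqref{eq:collision} give
\begin{equation}\label{eq:delta}
\delta(S)=\deg S-\frac{2g-2+n}5\rk S-\frac15\sum_{i=1}^n\rk\big(S_{p_i}\to V^{(i)}_\un\big).
\end{equation}

\begin{lemma}\label{lemma:irreducible}
The projective monodromy of $\mcE$ on $C\setminus D$ is irreducible.
\end{lemma}
\begin{proof}
The pure mapping class group of $(C,p_1,\ldots,p_n,x)$ acts irreducibly on the blocks, because $5$ is prime \cite{Rob01,KW18}. This group is generated by Dehn twists. Let $\gamma$ be a simple closed curve, and join it to $x$ by an arc. A neighbourhood of the union is a pair of pants bounded by $\gamma$, the puncture $x$ and a curve $\gamma'$. The quotient of the twists along $\gamma$ and $\gamma'$ is the monodromy of $\mcE$ along a loop. By the fusion rule, the colors of $(\gamma,\gamma')$ can only be $(\tau,\tau)$, $(\tau,\un)$ or $(\un,\tau)$. On the corresponding summands this monodromy acts, up to a common factor, by the three distinct scalars $1$ and $e^{\pm2\pi ih}$. The twist along $\gamma$ is scalar on each summand, so it is a polynomial in this monodromy. Thus a subspace invariant under $\pi_1(C\setminus D)$ is invariant under all Dehn twists.
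\end{proof}

\subsection{The Hodge cohomological field theory}

We use the following result, which we state for our modular functor only. See also \cite{DM22} for the extension to the boundary.

\begin{theorem}[\cite{God24}]\label{theorem:Godfard}
After a twist by fractional powers of line bundles, the bundles $V_{g,n}(\lambda_1,\ldots,\lambda_n)$ extend to flat bundles $V^\flat_{g,n}(\lambda_1,\ldots,\lambda_n)$ on smooth proper Deligne--Mumford stacks with coarse space $\oM_{g,n}$. These flat bundles carry polarizable complex variations of Hodge structure. The Hodge structures are preserved by permutations of the points and by propagation of the vacuum. They are preserved by factorization up to a shift of the Hodge degree that depends only on the color of the node.
\end{theorem}

Denote by $F^\bullet$ the Hodge filtration. By the theorem, the classes
\begin{equation}\label{eq:CohFT}
\Omega_{g,n}(\lambda_1,\ldots,\lambda_n):=\sum_dy^d\ch\big(\gr_F^dV^\flat_{g,n}(\lambda_1,\ldots,\lambda_n)\big)\in H^*(\oM_{g,n},\mbQ)[y^{\pm1}]
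\end{equation}
form a CohFT with unit $\un$. The invariant Hermitian form has sign $(-1)^d$ in Hodge degree $d$. So at $y=-1$ we obtain the CohFT of \cite{DM22}, up to the choice of the signs of the Hermitian forms.\\

Enlarging $B$ if necessary, we can pull $V^\flat_{g,n+1}$ back to $B$. The result differs from $\mcF$ by a flat line bundle. Therefore $F$ induces a filtration of $\mcF$, and the degrees of its graded pieces are the coefficients of the integral of $\Omega_{g,n+1}(\tau,\ldots,\tau)$ over the fiber $C$ of $\oM_{g,n+1}\to\oM_{g,n}$.

\begin{lemma}\label{lemma:four points}
The rank $2$ bundle $V^\flat_{0,4}$ has two consecutive Hodge degrees. The Hodge line subbundle has degree $1/5$, and at each boundary point it is the channel of color $\un$.
\end{lemma}
\begin{proof}
Take $C=\mbP^1$ and $n=3$. For four points, the line bundle in~\eqref{eq:injection} is trivial, so $\dim W_1=1$ and $W_d=0$ for $d\ge2$. For three points, $W_d=0$ for $d\ge1$. The spaces of blocks have dimensions $2$ and $1$, so $T_0$ is nonzero on each of them. By~\eqref{eq:collision}, $T_0$ maps $\mcF$ onto the pullback of $\omega_C^{-1/5}(-D/5)$, which has degree $-1/5$. The kernel has degree $1/5$, and over $p_i$ it is the channel of color $\un$.

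Since $\mcF$ has a subbundle of positive degree, its projective monodromy is not unitary. Hence the Higgs field is nonzero, there are two consecutive Hodge degrees, and the Hodge line subbundle has positive degree. A bundle of rank $2$ and degree $0$ has at most one line subbundle of positive degree.
\end{proof}

We are free to add $\alpha(g-1)+\beta\cdot\#\{i\,|\,\lambda_i=\tau\}$ to all Hodge degrees. This only rescales the metric and the vector $\tau$. We use this freedom to place $V_{0,3}(\tau,\tau,\tau)$ in degree $0$ and $V_{0,3}(\un,\un,\un)$ in degree~$-1$. Let $e$ be the degree of $V_{0,3}(\tau,\tau,\un)$. By the unit axiom, nodes of colors $\un$ and $\tau$ shift the degree by $1$ and $-e$. The two channels of $V_{0,4}$ therefore have degrees $2e+1$ and $-e$, and Lemma~\ref{lemma:four points} gives $e=0$. Thus the Frobenius algebra of $\Omega$ is
\begin{equation}\label{eq:algebra}
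A=\mbQ(y)[\tau]/(\tau^2-\tau-y),\qquad\eta(\un,\un)=y^{-1},\quad\eta(\un,\tau)=0,\quad\eta(\tau,\tau)=1.
\end{equation}
Throughout the paper we use the notation
$$
s:=\sqrt{1+4y}\in1+y\mbQ[[y]],\qquad t:=\frac{1+s}2,\qquad\vartheta:=y\frac{\d}{\d y}=\frac{s^2-1}{2s}\frac{\d}{\d s}.
$$
Note that $t(t-1)=y$, $\vartheta\log t=(t-1)/s$ and $\vartheta\log s=2y/s^2$. We identify $A$ with the field $\mbQ(s)\subset\mbQ((y))$ by $\tau\mapsto t$, and we denote the conjugation $s\mapsto-s$ by a bar. Then $\bar t=-y+O(y^2)$.

\begin{proposition}\label{proposition:Hodge numbers}
Let $P_{g,n}(y):=\sum_dy^d\rk\gr^d_FV_{g,n}$ and $Q_{g,n}:=(ts)^{g-1}t^n$.\\
1. We have $P_{g,n}=Q_{g,n}+\overline{Q_{g,n}}$. This is a polynomial of degree at most $g-1+n/2$, and it is congruent to $Q_{g,n}$ modulo $y^{g-1+n}$.\\
2. For a fiber $C$ of the map $\oM_{g,n+1}\to\oM_{g,n}$, we have
\begin{equation}\label{eq:Hodge degrees}
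\int_C\Omega_{g,n+1}(\tau,\ldots,\tau)=\frac{y-1}5\,(2g-2+n-2\vartheta)P_{g,n}.
\end{equation}
\end{proposition}
\begin{proof}
The handle element of $A$ is $y+\tau^2=ts$, so $P_{g,n}$ is the trace of $(ts)^{g-1}t^n$. We can also compute $P_{g,n}$ at a maximally degenerate curve, as a sum over the admissible colorings of the edges of its dual graph. Let $N_j$ be the number of vertices at which the color $\tau$ appears $j$ times. Then $N_1=0$ and $N_0+N_2+N_3=2g-2+n$. There are $(3N_0+N_2)/2$ edges of color $\un$, so the coloring has Hodge degree
$$
d=\frac{3N_0+N_2}2-N_0=\frac{2g-2+n-N_3}2.
$$
This proves Part 1.

For Part 2, take the fiber over the same degenerate curve. It consists of one copy of $\oM_{0,4}$ for each vertex. A flat line bundle has degree $0$, so a vertex contributes only when its three colors equal $\tau$. By Lemma~\ref{lemma:four points}, it then contributes the factor $(y-1)/5$. A coloring of degree $d$ has $N_3=2g-2+n-2d$ such vertices.
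\end{proof}

\section{Rogers--Ramanujan series and powers of a curve}\label{section:series}

The aim of this section is to compute the dimensions of the spaces $W_d(M)$ and the Chern characters of the bundles that they form. Conformal blocks play no role here.

\subsection{A Riemann--Roch formula}

Consider the series
$$
G(y;q):=\sum_{d\ge0}\frac{y^dq^{d^2}}{(1-q)(1-q^2)\cdots(1-q^d)}.
$$
We substitute $q=e^z$ and regard the result as an element of $\mbQ((z))[[y]]$.\\

Let $\pi\colon\mcC\to S$ be a smooth projective family of curves over a smooth quasi-projective base, and let $M$ be a line bundle on $\mcC$. Put $\psi=c_1(\omega_\pi)$ and $m=c_1(M)$. Let $\pi_d\colon\mcC^d\to S$ be the fiber power and $\Delta=\sum_{i<j}\Delta_{ij}$ the sum of its diagonals. Define
$$
Z(M):=\sum_{d\ge0}y^d\ch\Big(\big(R\pi_{d*}M^{\boxtimes d}(-2\Delta)\big)^{S_d}\Big)\in H^*(S,\mbQ)[[y]].
$$
A symmetric section that vanishes on a diagonal vanishes there to even order. So the $S_d$-invariant sections of $M^{\boxtimes d}(-2\Delta)$ on a fiber form the space $W_d(M)$.

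\begin{proposition}\label{proposition:Riemann-Roch}
The series $\Phi(y,z):=z\log G(y;e^z)$ belongs to $y\mbQ[[y,z]]$, and
\begin{equation}\label{eq:Riemann-Roch}
Z(M)=\exp\Big(-\pi_*\Phi\big(ye^{m-\psi},\psi\big)\Big).
\end{equation}
\end{proposition}
\begin{proof}
We average the Lefschetz--Riemann--Roch formula \cite{BFQ79} over $S_d$. The fixed locus of a permutation with cycles of lengths $k_1,\ldots,k_r$ is $\mcC^r$. The permutation acts trivially on the restriction of $M^{\boxtimes d}(-2\Delta)$ to this locus, and the restriction has first Chern class
$$
\sum_ak_am_a+\sum_ak_a(k_a-1)\psi_a-2\sum_{a<b}k_ak_b\Delta_{ab}.
$$
A cycle of length $k$ contributes to the conormal bundle the tensor products of $\omega_\pi$ with the nontrivial characters of $\mbZ/k$. Together with the Todd class, it gives the factor $-\psi/(1-e^{k\psi})$. Therefore,
\begin{equation}\label{eq:sum over cycles}
Z(M)=\sum_{r\ge0}\frac1{r!}\sum_{k_1,\ldots,k_r\ge1}\pi_{r*}\left(\prod_{a=1}^r\frac{-\psi_a\,(ye^{m_a})^{k_a}e^{k_a(k_a-1)\psi_a}}{k_a(1-e^{k_a\psi_a})}\prod_{a<b}e^{-2k_ak_b\Delta_{ab}}\right).
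\end{equation}
Since $\Delta_{ab}^2=-\psi_a\Delta_{ab}$, we have
$$
e^{-2k_ak_b\Delta_{ab}}=1+\Delta_{ab}\frac{1-e^{2k_ak_b\psi_a}}{\psi_a}.
$$
Expand the last product in~\eqref{eq:sum over cycles} as a sum over graphs with vertices $1,\ldots,r$. The contribution of a graph is the product of the contributions of its connected components. For a connected graph with $r$ vertices and $l$ edges, the product of the classes $\Delta_{ab}$ over the edges is $(-\psi)^{l-r+1}$ times the class of the small diagonal. By the exponential formula,
$$
\log Z(M)=\pi_*\Psi(ye^m,\psi)
$$
for a series $\Psi\in y\mbQ[[y,z]]$ that depends neither on the family nor on $M$.\\

To find $\Psi$, make in~\eqref{eq:sum over cycles} the formal substitutions $m_a=0$, $\psi_a=z$, $\Delta_{ab}=-z$, and replace $\pi_{r*}$ by multiplication by $(-z)^{-r}$. This corresponds to the equivariant affine line. The graph expansion goes through unchanged and gives $\exp(-\Psi(y,z)/z)$. On the other hand, if $d=\sum k_a$, then $\sum_ak_a(k_a-1)+2\sum_{a<b}k_ak_b=d(d-1)$. So, with $q=e^z$, the sum~\eqref{eq:sum over cycles} becomes
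$$
\sum_{d\ge0}y^dq^{d(d-1)}\,[u^d]\exp\Big(\sum_{k\ge1}\frac{u^k}{k(1-q^k)}\Big)=\sum_{d\ge0}\frac{y^dq^{d(d-1)}}{(1-q)\cdots(1-q^d)}=G(y/q;q).
$$
Hence $\Phi(y,z)=-\Psi(ye^z,z)$, which proves both statements.
\end{proof}

\subsection{The expansion at $q=1$}

By Proposition~\ref{proposition:Riemann-Roch}, we can write
$$
\log G(y;e^z)=\sum_{k\ge-1}a_kz^k,\qquad\log G(ye^z;e^z)=\sum_{k\ge-1}b_kz^k,\qquad a_k,b_k\in y\mbQ[[y]],\quad a_{-1}=b_{-1}.
$$
These coefficients can be computed recursively. The identity $G(y;q)=G(yq;q)+yqG(yq^2;q)$ shows that the ratio $f(y,z):=G(y;e^z)/G(ye^z;e^z)$ satisfies
\begin{equation}\label{eq:recursion}
\big(f(y,z)-1\big)f(ye^z,z)=ye^z,\qquad\log f=\sum_k(a_k-b_k)z^k=\big(1-e^{z\vartheta}\big)\sum_ka_kz^k.
\end{equation}
The first equation gives $f(y,0)=t$. It determines each further coefficient of $f$ by a division by $s$, so these coefficients lie in $\mbQ[s^{\pm1}]$. We find
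$$
\log f=\log t+\frac y{s^2}z-\frac{y(y-1)}{2s^5}z^2+O(z^3).
$$
The second equation then determines the series $\vartheta a_k$ one after another. Integrating, we obtain
\begin{gather}
\vartheta a_{-1}=-\log t,\qquad a_0=\frac12\log\frac ts,\qquad b_0=-\frac12\log(ts),\label{eq:a0}\\
a_1=\frac1{60}+\frac{(y-1)(6s-5)}{60s^3},\qquad b_1=-\frac{11}{60}-\frac{(y-1)(6s+5)}{60s^3}.\label{eq:a1}
\end{gather}

\begin{definition}\label{definition:series}
The normalized Rogers--Ramanujan series are the following elements of $\mbQ[[y,z]]$:
\begin{align*}
\mcH(z)&:=\sqrt{ts}\,e^{-a_{-1}/z}\cdot e^{11z/60}G(ye^z;e^z)=\exp\Big(\frac{11z}{60}+\sum_{k\ge1}b_kz^k\Big),\\
\mcG(z)&:=\sqrt{ts}\,e^{-a_{-1}/z}\cdot e^{-z/60}G(y;e^z)=t\exp\Big(-\frac z{60}+\sum_{k\ge1}a_kz^k\Big).
\end{align*}
\end{definition}

\subsection{Line bundles of large degree}

\begin{proposition}\label{proposition:dimensions}
Let $M$ be a line bundle of degree $4g-4+n$ on a smooth curve $C$ of genus $g$, with $n\ge2g+4$.\\
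1. For $d\le n-2$ and $i>0$, we have $H^i(C^d,M^{\boxtimes d}(-2\Delta))^{S_d}=0$.\\
2. We have $\sum_dy^d\dim W_d(M)=P_{g,n}(y)$.
\end{proposition}
\begin{proof}
1. These groups are the cohomology groups of a line bundle $L$ on the symmetric power $C^{(d)}$ whose pullback to $C^d$ is $M^{\boxtimes d}(-2\Delta)$. The canonical bundle of $C^{(d)}$ pulls back to $\omega_C^{\boxtimes d}(-\Delta)$. Choose $p\in C$ and put $N=M\otimes\omega_C^{-1}(-p)$. Then $L\otimes\omega_{C^{(d)}}^{-1}$ pulls back to $N^{\boxtimes d}(-\Delta)\otimes\mcO(p)^{\boxtimes d}$. The first factor is the pullback of the determinant of the tautological bundle, whose fiber at a divisor $E$ is $H^0(N|_E)$. This bundle is globally generated, because $\deg N\ge2g-1+d$. The second factor is ample. So $L\otimes\omega_{C^{(d)}}^{-1}$ is ample, and Kodaira vanishing applies.\\

2. Apply~\eqref{eq:Riemann-Roch} over a point. By~\eqref{eq:a0},
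$$
Z(M)=\exp\big(-(2g-2+n)\vartheta a_{-1}-(2g-2)a_0\big)=Q_{g,n}.
$$
By Part 1 and Proposition~\ref{proposition:Hodge numbers}, the required equality holds in degrees $d\le n-2$. Since $n-2>g-1+n/2\ge\deg P_{g,n}$, it gives $W_{n-2}(M)=0$. Fixing all but $n-2$ of the variables, we see that $W_d(M)=0$ for all $d\ge n-2$.
\end{proof}

Under the assumption of the proposition, the spaces $W_d(M)$ form vector bundles $\mcW_d$ in any smooth family, and
\begin{equation}\label{eq:truncation}
\sum_dy^d\ch\mcW_d\equiv Z(M)\pmod{y^{n-1}}.
\end{equation}
Moreover, $\sum_d\dim W_d(M)=P_{g,n}(1)=\rk V_{g,n}$. Therefore, {\it for $n\ge2g+4$, all the maps~\eqref{eq:injection} are isomorphisms}, and $K^d$ and $F^d$ have the same rank.\\

\section{The Hodge filtration and the stress tensor}\label{section:filtration}

We now show that the filtration by correlators is the Hodge filtration itself.

\begin{theorem}\label{theorem:filtration}
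Let $n\ge2g+6$. For every smooth curve $C$ of genus $g$ with $n$ marked points of color~$\tau$, we have $F^d=K^d$ for all $d$. The correlator $T_d$ induces an isomorphism
$$
\gr_F^dV_{g,n}\cong\mcW_d
$$
of vector bundles on $\cM_{g,n}$, where $\mcW_d$ has fibers $W_d(\omega_C^2(p_1+\cdots+p_n))$.
\end{theorem}

The proof rests on the following extremal property of Hodge filtrations. We call a finite decreasing filtration $K$ of a flat bundle by holomorphic subbundles {\it transversal} if $\nabla K^d\subset K^{d-1}\otimes\Omega^1$ for all $d$. Its {\it degree} is $\deg K:=\sum_d\deg K^d$. The sum is finite, because a flat bundle has degree $0$.

\begin{lemma}\label{lemma:extremal}
Let $(\mcF,\nabla,F)$ be a polarizable complex variation of Hodge structure on a smooth projective curve $B$, and let $K$ be a transversal filtration of $\mcF$. Suppose that a finite group $\Gamma$ acts on $B$ and on the flat projective bundle $\mbP(\mcF)$, preserving $F$ and $K$, and that no proper nonzero flat subbundle is $\Gamma$-invariant. Then $\deg K\le\deg F$, and equality holds only if $K$ is a shift of $F$.
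\end{lemma}
\begin{proof}
By \cite{Sim92}, the Higgs bundle $\gr_F\mcF$ is polystable of degree $0$, and its Higgs subsheaves of degree $0$ correspond bijectively to the flat subbundles of $\mcF$. The correspondence is functorial and commutes with twisting by flat line bundles. Hence every proper nonzero $\Gamma$-invariant Higgs subsheaf has negative degree.

For $m\in\mbZ$, put
$$
S_m:=\bigoplus_p\mathrm{Im}\big(K^{p+m}\cap F^p\to\gr^p_F\mcF\big).
$$
Since both filtrations are transversal, $S_m$ is a Higgs subsheaf, and it is $\Gamma$-invariant. Consider the coherent sheaves $E^{p,d}:=\gr_K^d\gr_F^p\mcF\cong\gr_F^p\gr_K^d\mcF$, which may have torsion. Their degrees add up to $0$, and $\deg S_m=\sum_{d-p\ge m}\deg E^{p,d}$. Therefore,
$$
\deg K-\deg F=\sum_{p,d}(d-p)\deg E^{p,d}=\sum_m\deg S_m\le0.
$$
In the case of equality, each $S_m$ is either zero or the whole of $\gr_F\mcF$. So there is an $m$ such that $E^{p,d}=0$ for $d\ne p+m$, which means that $F^p=K^{p+m}$ for all $p$.
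\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:filtration}]
We change the notation and denote the number of marked points by $n+1$, so that $n-1\ge2g+4$. Fix $(C,p_1,\ldots,p_n)$ and let the last point $x$ move, as in Section~\ref{subsection:moving point}. In this proof, $\mcW_d$ is the bundle on $C$ with fibers $W_d(\omega_C^2(D+x))$, $x\in C$.\\

{\it Step 1: the filtration at the points $p_i$.} Define $K^d\subset\mcE_{p_i}=V^{(i)}_\tau\oplus V^{(i)}_\un$ by the equations
$$
T_j(\varphi_\tau)+T_j(\varphi_\un)=0,\qquad j<d.
$$
The correlators of $\varphi_\un$ are regular at $p_i$. Taking the coefficient of the double pole at $p_i$ and using~\eqref{eq:Ward at a point}, we get
\begin{equation}\label{eq:channels}
(\varphi_\tau,\varphi_\un)\in K^d\quad\Longrightarrow\quad\varphi_\tau\in K^{d-1}V^{(i)}_\tau,\quad\varphi_\un\in K^{d-1}V^{(i)}_\un.
\end{equation}
In particular, $K^d=0$ for large $d$. The first nonzero correlator of an element of $\mcE_{p_i}$ vanishes on the diagonals, has at most a double pole at $p_i$, and has at most simple poles at the other marked points. Thus $K^d/K^{d+1}$ injects into $W_d(\omega_C^2(D+x))$ for every $x\in C$, including $x=p_i$.

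By Proposition~\ref{proposition:dimensions}, the total dimensions agree, so these injections are isomorphisms. The spaces $K^d$ are locally cut out by holomorphic linear equations and have constant dimension. Hence they are subbundles of $\mcE$ over the whole of $C$, and $K^d/K^{d+1}\cong\mcW_d$. By~\eqref{eq:connection}, the induced filtration of $\mcF$ is transversal.\\

{\it Step 2: the degrees of the bundles $\mcW_d$.} Apply Proposition~\ref{proposition:Riemann-Roch} to the second projection $C\times C\to C$ and to $M=\mathrm{pr}_1^*(\omega_C^2(D))\otimes\mcO(\Delta)$. The class $u=m-\psi=\psi+\mathrm{pr}_1^*D+\Delta$ satisfies
$$
u^2=2g-2+2n,\qquad u\psi=2g-2,\qquad\psi^2=0.
$$
The quadratic part of $\Phi(ye^u,\psi)$ is $\frac12u^2\vartheta^2a_{-1}+u\psi\,\vartheta a_0+\psi^2a_1$. By~\eqref{eq:a0}, we have $\vartheta^2a_{-1}=-\frac{t-1}s$ and $\vartheta a_0=\frac{t-1}{2s}-\frac y{s^2}$. Write $Q=Q_{g,n}$. The rank part of $Z(M)$ is $tQ$, so~\eqref{eq:truncation} gives
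\begin{equation}\label{eq:degree of W}
\sum_dy^d\deg\mcW_d\equiv tQ\Big(\frac{n(t-1)}s+\frac{(2g-2)y}{s^2}\Big)=yQ\Big(\frac ns+\frac{(2g-2)t}{s^2}\Big).
\end{equation}
Here and in Step 3, congruences are modulo $y^{n-1}$.\\

{\it Step 3: comparison with the Hodge degrees.} By propagation of the vacuum, $V_\un^{(i)}$ is a fiber of $V_{g,n-1}$. Since $n-1\ge2g+4$, the dimensions of its graded pieces for $K$ are the coefficients of $P_{g,n-1}$. Define numbers $e_d$ by
$$
\sum_de_dy^d:=\sum_dy^d\deg\mcW_d-\frac{2g-2+n}5P_{g,n+1}-\frac n5\,yP_{g,n-1}.
$$
Formulas \eqref{eq:delta} and \eqref{eq:channels} imply that
\begin{equation}\label{eq:lower bound}
\delta(K^d)\ge\sum_{j\ge d}e_j.
\end{equation}
We have $P_{g,n+1}\equiv tQ$ and $yP_{g,n-1}\equiv(t-1)Q$. Also,
$$
(2g-2+n)t+n(t-1)=s^2\Big(\frac ns+\frac{(2g-2)t}{s^2}\Big).
$$
Together with \eqref{eq:degree of W} and the identity $y-s^2/5=(y-1)/5$, this gives
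\begin{equation}\label{eq:e}
\sum_de_dy^d\equiv\frac{y-1}5\,Q\Big(\frac ns+\frac{(2g-2)t}{s^2}\Big).
\end{equation}
On the other hand, $P_{g,n}\equiv Q$ and
$$
\frac{(2g-2+n-2\vartheta)Q}Q=n\Big(1-\frac{2(t-1)}s\Big)+(2g-2)\Big(1-\frac{t-1}s-\frac{2y}{s^2}\Big)=\frac ns+\frac{(2g-2)t}{s^2}.
$$
So the polynomials \eqref{eq:Hodge degrees} and $\sum e_dy^d$ are congruent. Both have degree at most $g+n/2<n-1$, hence they are equal. In other words, $e_d=\deg\gr^d_F\mcF$. Summing~\eqref{eq:lower bound} over $d$, we obtain $\deg K\ge\deg F$ on $\mcF$.\\

{\it Step 4: conclusion.} We can assume that $\nu\colon B\to C$ is Galois, with group $\Gamma$. This group acts on $\mbP(\mcF)$ and preserves both filtrations, since over $C\setminus D$ they are pulled back from $\mcE$. A $\Gamma$-invariant flat subbundle descends to $C\setminus D$, so by Lemma~\ref{lemma:irreducible} it is zero or the whole bundle. A twist by a flat line bundle makes $\mcF$ polarizable and does not change degrees. By Lemma~\ref{lemma:extremal}, $K$ is a shift of $F$. The ranks of $K^d$ and $F^d$ agree, so the shift is zero. Since $C$, $p_1,\ldots,p_n$ and $x$ were arbitrary, the theorem follows.
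\end{proof}

\section{The $R$-matrix}\label{section:R-matrix}

In this last section, we pass from smooth curves with many marked points to all stable curves. The tool is the action of the Givental group on CohFTs.

\subsection{Semisimple CohFTs on the moduli spaces of smooth curves}

We follow the conventions of \cite[Section 2]{PPZ15}. Teleman's theorem \cite{Tel12} states that a semisimple CohFT with unit is obtained from its degree $0$ part by the unit-preserving action of a unique series $R(z)=\Id+O(z)$ satisfying $R(z)R^*(-z)=\Id$. We apply it to $\Omega$ after embedding $\mbQ(y)$ into $\mbC$. By uniqueness, $R$ is fixed by all automorphisms of $\mbC$ over $\mbQ(y)$, so $R(z)\in\End_{\mbQ(y)}(A)[[z]]$. Write
$$
R^{-1}(z)\un=\exp\Big(\sum_{k\ge1}\beta_kz^k\Big),\qquad R^{-1}(z)\tau=t\,\rho(z),\qquad\beta_k\in A,\quad\rho\in1+zA[[z]].
$$
On $\cM_{g,n}$, only the stable graph without edges contributes to the action of $R$. This gives
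\begin{equation}\label{eq:smooth part}
\Omega_{g,n}(\tau,\ldots,\tau)\big|_{\cM_{g,n}}=X+\overline X,\qquad X=Q_{g,n}\exp\Big(-\sum_{k\ge1}\beta_k\kappa_k\Big)\prod_{i=1}^n\rho(\psi_i).
\end{equation}
Here $\kappa_k=\pi_*(\xi^{k+1})$, where $\xi=c_1(\omega_\pi(D))$ on the universal curve.

\subsection{The main theorem}

\begin{theorem}\label{theorem:R-matrix}
The coefficients of the series $\mcH(z)$ and $\mcG(z)$ of Definition~\ref{definition:series} belong to $A=\mbQ(s)$. The $R$-matrix of the Hodge CohFT~\eqref{eq:CohFT} of the Fibonacci conformal blocks is given by
$$
R^{-1}(z)\un=\mcH(z),\qquad R^{-1}(z)\tau=\mcG(z).
$$
Its entries in the basis $\un,\tau$ have coefficients in $\mbQ[y^{\pm1},(1+4y)^{-1}]$. In particular, its value at $y=-1$ is the $R$-matrix of the CohFT of higher Toledo invariants.
\end{theorem}
\begin{proof}
Let $g\ge4$ and $n\ge2g+6$. We first apply Proposition~\ref{proposition:Riemann-Roch} to the universal curve over $\cM_{g,n}$, or rather over a finite \'etale cover of it, with $M=\omega_\pi^2(D)$. Then $m-\psi=\xi$ and $\psi=\xi-\sum D_i$, where the $D_i$ are the marked sections. The sections are disjoint, $\xi D_i=0$ and $D_i^2=-\psi_iD_i$. Therefore,
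$$
-\pi_*\Phi(ye^\xi,\psi)=-\pi_*\Phi(ye^\xi,\xi)+\sum_{i=1}^n\frac{\Phi(y,\psi_i)-\Phi(y,0)}{\psi_i}=-\sum_{k\ge0}b_k\kappa_k+\sum_{i=1}^n\sum_{k\ge0}a_k\psi_i^k.
$$
By Theorem~\ref{theorem:filtration} and~\eqref{eq:truncation},
\begin{equation}\label{eq:ch of V}
\sum_dy^d\ch\big(\gr^d_FV_{g,n}\big)\equiv Q_{g,n}\exp\Big(-\sum_{k\ge1}b_k\kappa_k+\sum_{i=1}^n\sum_{k\ge1}a_k\psi_i^k\Big)\pmod{y^{n-1}}.
\end{equation}

To pass from $V_{g,n}$ to the flat bundle $V_{g,n}^\flat$, we have to multiply by $\exp(-c_1(V_{g,n})/\rk V_{g,n})$. Let $Y=Q_{g,n}(-b_1\kappa_1+a_1\sum\psi_i)$. By~\eqref{eq:a1} and since $g\ge4$, the coefficients of $Y$ are polynomials in $s$ of degree at most $2g-2+n$. Hence $Y+\overline Y$ is a polynomial in $y$ of degree at most $g-1+n/2$, and it is congruent to $Y$ modulo $y^{n-1}$. By~\eqref{eq:ch of V}, it equals $\sum y^dc_1(\gr_F^dV_{g,n})$. Setting $y=1$ in~\eqref{eq:a1}, we find
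$$
\frac{c_1(V_{g,n})}{\rk V_{g,n}}=\frac{11}{60}\kappa_1+\frac1{60}\sum_{i=1}^n\psi_i.
$$
Thus, writing $\log\mcH(z)=\sum_{k\ge1}h_kz^k$, we obtain
\begin{equation}\label{eq:ch of flat V}
\Omega_{g,n}(\tau,\ldots,\tau)\big|_{\cM_{g,n}}\equiv Q_{g,n}\exp\Big(-\sum_{k\ge1}h_k\kappa_k\Big)\prod_{i=1}^n\frac{\mcG(\psi_i)}t\pmod{y^{n-1}}.
\end{equation}

Now fix $k\ge1$. If $g$ is large enough in terms of $k$, then for every $n$ the monomials of degree $k$ in $\kappa_1,\kappa_2,\ldots$ and $\psi_1,\ldots,\psi_n$ are linearly independent in $H^{2k}(\cM_{g,n},\mbQ)$ \cite{Mil86,Loo96}. Compare the coefficients of $\kappa_k$ in \eqref{eq:smooth part} and \eqref{eq:ch of flat V}, and divide by $Q_{g,n}$, which is a unit in $\mbQ[[y]]$. We get
$$
\beta_k+\frac{\overline{Q_{g,n}}}{Q_{g,n}}\,\overline{\beta_k}-h_k\in y^{n-1}\mbQ[[y]].
$$
The elements $\beta_k$, $\overline{\beta_k}$ and $h_k$ of $\mbQ((y))$ do not depend on $n$, whereas $\overline{Q_{g,n}}$ is divisible by $y^{g-1+n}$. Letting $n\to\infty$, we conclude that $\beta_k=h_k$. In the same way, the coefficients of $\psi_1^k$ give $\rho=\mcG/t$. This proves the formula for $R^{-1}$, and it shows that $a_k,b_k\in\mbQ(s)$ for $k\ge1$.\\

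It remains to locate the poles. The ring $\Lambda=\mbQ[s^{\pm1},(s^2-1)^{-1}]$ is preserved by $\vartheta$. It contains $\vartheta^2a_{-1}$, $\vartheta a_0$ and the coefficients of the positive powers of $z$ in $\log f$. Suppose that $a_1,\ldots,a_{k-1}\in\Lambda$. By~\eqref{eq:recursion}, $\vartheta a_k\in\Lambda$, so the derivative of the rational function $a_k(s)$ has no finite poles outside $\{0,\pm1\}$. Hence $a_k\in\Lambda$, and then also $b_k\in\Lambda$. Finally, $\Lambda$ is a free module over $\mbQ[y^{\pm1},(1+4y)^{-1}]$ with basis $1,t$. So the formula expressing $\Omega$ through $R$ can be specialized at any $y\ne0,-\frac14$.
\end{proof}

\begin{remark}
Written out, the theorem gives the following formula on $\oM_{g,n}$, for all $g,n$ with $2g-2+n>0$ and all colors. For $a\in A$, put $a_+=a$ and $a_-=\bar a$, and extend this notation to series in $z$. Let $U^\un=\mcH$ and $U^\tau=\mcG$. Then
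\begin{multline*}
\Omega_{g,n}(\lambda_1,\ldots,\lambda_n)=\sum_{\Gamma}\sum_{\sigma\colon V(\Gamma)\to\{\pm\}}\frac{1}{|\Aut\Gamma|}\,\iota_{\Gamma*}\Bigg[\prod_{v\in V(\Gamma)}\Big((ts)^{g(v)-1}e^{-\sum h_k\kappa_k}\Big)_{\sigma(v)}\prod_{i=1}^nU^{\lambda_i}_{\sigma_i}(\psi_i)\\
\times\prod_{e\in E(\Gamma)}\frac{y+t_{\sigma'}t_{\sigma''}-y\mcH_{\sigma'}(\psi')\mcH_{\sigma''}(\psi'')-\mcG_{\sigma'}(\psi')\mcG_{\sigma''}(\psi'')}{\psi'+\psi''}\Bigg].
\end{multline*}
Here $\Gamma$ runs over the stable graphs of type $(g,n)$, $\iota_\Gamma$ is the gluing map, $\sigma_i$ is the sign of the vertex carrying the $i$-th leg, and $\sigma',\sigma''$ and $\psi',\psi''$ are the signs and the psi classes at the two ends of the edge $e$.
\end{remark}

\begin{remark}
At $y=1$, the classes~\eqref{eq:CohFT} are Chern characters of flat bundles, so $R=\Id$. Thus the coefficients of all positive powers of $z$ in $\mcH$ and $\mcG$ vanish at $y=1$. This is the formal counterpart of the modularity of the Rogers--Ramanujan functions.
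\end{remark}

\subsubsection{Example: higher Toledo invariants}

One more step of the recursion~\eqref{eq:recursion} gives
\begin{align*}
\log\mcH(z)&=-\frac{(y-1)(6s+5)}{60s^3}\,z+\frac{ty(y-1)}{2s^6}\,z^2+O(z^3),\\
\log\frac{\mcG(z)}t&=\frac{(y-1)(6s-5)}{60s^3}\,z-\frac{(t-1)y(y-1)}{2s^6}\,z^2+O(z^3).
\end{align*}
At $y=-1$, we have $s^2=-3$ and $\tau^2=\tau-1$. In the basis $\un,\tau$, we obtain
$$
R^{-1}(z)\big|_{y=-1}=\Id+\frac z{270}\begin{pmatrix}-23&-10\\10&23\end{pmatrix}+\frac{z^2}{48600}\begin{pmatrix}143&-1920\\-1920&143\end{pmatrix}+O(z^3).
$$
The linear term governs the ordinary Toledo invariants, which were computed in \cite{DM22}. The further terms determine the higher ones.\\

We end with a question. For the $(2,2k+1)$ minimal model, the analogue of $W_d(M)$ consists of the symmetric sections that vanish when $k$ of the points coincide. One may expect that the $R$-matrix is then given by the Andrews--Gordon series. Our proof does not cover this case, because it relies on the vanishing of the higher cohomology in Proposition~\ref{proposition:dimensions} throughout the range of Hodge degrees.

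\end{document}
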